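\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}
\usepackage[margin=3.2cm]{geometry}

\title[]{Compact K-contact manifolds with positive bisectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\ev}{\operatorname{ev}}

\begin{document}

\begin{abstract}
We prove a Frankel theorem for K-contact manifolds, with no integrability assumption. If the transverse bisectional curvature of a compact K-contact manifold dominates an explicit quadratic expression in the Nijenhuis tensor, then the manifold is covered by the standard smooth sphere and its Reeb flow lifts to a linear flow (cf. Theorem \ref{thm: main}). With a larger constant, the same holds for transverse Hermitian metrics that are not induced by the contact form (cf. Theorem \ref{thm: hermitian}). The proof produces pseudoholomorphic orbifold spheres from an $L^2$ estimate, and replaces bend-and-break by a symplectic argument.
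\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Uniformization under positive curvature begins with the Frankel conjecture.

\begin{theorem}[\cite{Mor79,SY80}]
A compact K\"ahler manifold whose bisectional curvature is positive is biholomorphic to $\CP^n$.
\end{theorem}

\noindent Mok \cite{Mok88} treated nonnegative curvature. He and Sun carried both results over to Sasaki manifolds \cite{HS15,HS16}. Their theorem in the positive case reads as follows.

\begin{theorem}[\cite{HS16}]\label{thm: HS}
A compact simply connected Sasaki manifold with positive transverse bisectional curvature is a weighted Sasaki sphere.
\end{theorem}

\noindent Li and Zhou \cite{LZ25} proved the corresponding statement for Fano orbifolds with ample tangent bundle. Recently J.~Li \cite{Li26} used the work of He and Sun to uniformize compact Vaisman manifolds with nonnegative Chern bisectional curvature.

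All these proofs need an integrable complex structure, either to run the K\"ahler--Ricci or Sasaki--Ricci flow, to apply the second variation formula of Siu and Yau, or to reduce modulo $p$. The hypotheses, however, make sense without one. Dropping integrability from the definition of a Sasaki manifold gives a \emph{K-contact} manifold. This class is strictly larger, even among simply connected manifolds \cite{HT14}. We ask whether positive curvature still determines the manifold and its Reeb flow. We show that it does, provided the curvature dominates the Nijenhuis tensor pointwise. No pinching of the curvature is required, and no derivative of the Nijenhuis tensor enters the correction.

\subsection{Main theorems}
Let $\eta$ be a contact form on $S$ and put $\D=\ker\eta$. Let $J$ be a complex structure and $h$ a Hermitian metric on the bundle $\D$, both invariant under the Reeb flow. We write $B$ for the transverse bisectional curvature of the canonical (Chern) connection, $N$ for one quarter of the transverse Nijenhuis tensor, and $N_X^*$ for the adjoint of $N(X,\cdot)$; see Subsection \ref{subsec: transverse}. The structure is K-contact when $h=d\eta(\cdot,J\cdot)$.

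\begin{theorem}\label{thm: main}
Let $(S,\eta,J)$ be a compact connected K-contact manifold of dimension $2n+1\ge5$. Suppose that
\begin{equation}\label{eq: main}
B(X,Y)>2|N_X^*Y|^2\qquad\text{for all }p\in S\text{ and all nonzero }X,Y\in\D_p.
\end{equation}
Then there is a smooth covering map from the unit sphere $S^{2n+1}\subset\C^{n+1}$ to $S$, under which the Reeb flow lifts to
\[
(z_0,\dots,z_n)\longmapsto(e^{iw_0t}z_0,\dots,e^{iw_nt}z_n)
\]
for some positive numbers $w_0,\dots,w_n$.
\end{theorem}

For Sasaki manifolds $N=0$, and \eqref{eq: main} is the hypothesis of Theorem \ref{thm: HS}. The second theorem allows $h$ to be unrelated to $\eta$, just as Mori's theorem allows non-K\"ahler metrics.

\begin{theorem}\label{thm: hermitian}
Let $(S,\eta)$ be a compact connected contact manifold of dimension $2n+1\ge5$, with $J$ and $h$ invariant under the Reeb flow. Assume that, for a constant $\Lambda$,
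\begin{equation}\label{eq: Lambda}
d\eta(X,JX)\ge|X|^2,\qquad |d\eta(X,Y)|\le\Lambda|X||Y|\qquad(X,Y\in\D).
\end{equation}
If $B(X,Y)>2(1+2\Lambda)^2|N_X^*Y|^2$ for all nonzero $X,Y\in\D_p$ and all $p$, then the conclusion of Theorem \ref{thm: main} holds.
\end{theorem}

\begin{remark}
Both theorems identify the smooth manifold and the flow. We do not prove that the contact structure is standard, and we do not treat nonnegative curvature; see Subsection \ref{subsec: questions}.
\end{remark}

\subsection{Outline of the paper}
\begin{enumerate}
\item Section \ref{sec: prelim} reduces the problem to a circle action and recalls the theory of pseudoholomorphic curves in the quotient orbifold.
\item Section \ref{sec: estimate} proves an estimate of H\"ormander type \cite{Hor65} for the linearized Cauchy--Riemann operator, which is only real linear. This is the only place where curvature is used.
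\item Section \ref{sec: existence} constructs an entire curve of finite area. We first obtain an entire curve with bounded derivative, and then repeatedly increase its derivative while barely moving it at large distance. The perturbation lemma for both steps is in Appendix \ref{app}.
\item Section \ref{sec: least area} shows that only finitely many curves of least area join two given points. Otherwise they would form a compact exact symplectic orbifold of positive dimension.
\item Section \ref{sec: covering} assembles these curves into the covering map, and gives applications and questions.
\end{enumerate}

Sweeping out a space by minimal curves through a point is Mori's strategy \cite{Mor79}, used for orbifolds in \cite{LZ25}. Pseudoholomorphic versions go back to Gromov \cite{Gro85} and, for contact three-manifolds, to Hofer, Wysocki and Zehnder \cite{HWZ95}. Our estimate plays the role that automatic transversality \cite{HLS97} plays in real dimension four. Lemma \ref{lem: hardy} adapts a device of Berndtsson and Charpentier \cite{BC00}. The two-form of Section \ref{sec: least area} is the familiar $L^2$ form on a space of maps (cf. \cite{Don99}).

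\section{Preliminaries}\label{sec: prelim}

\subsection{Transverse almost Hermitian geometry}\label{subsec: transverse}
A hypersurface transverse to the Reeb field $\xi$ has tangent bundle identified with $\D$. It therefore carries an almost Hermitian structure $(J,h)$ and the closed form $\omega=d\eta$. Its \emph{canonical connection} is the unique connection with $\nabla h=\nabla J=0$ whose torsion satisfies $T(JX,Y)=T(X,JY)$ (cf. \cite{Gau97}). The torsion is the sum of a complex bilinear part and the part
\[
N(X,Y)=\tfrac14\big([JX,JY]-J[JX,Y]-J[X,JY]-[X,Y]\big),
\]
which is antilinear in each variable. With $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$, we put
\[
B(X,Y)=h\big(R(X,JX)JY,Y\big).
\]
By compactness, the hypothesis of either main theorem gives constants $c>0$ and $0<\theta<1$ such that
\begin{equation}\label{eq: theta}
4|N_X^*Y|^2\le\theta^2\big(2B(X,Y)-c|X|^2|Y|^2\big).
\end{equation}
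In Theorem \ref{thm: hermitian} we can take $\theta<1/(1+2\Lambda)$.

The Reeb flow preserves the metric $\eta\otimes\eta+h$. Its closure is thus a torus $\mathbb T$, which preserves $\eta$, $J$ and $h$. For $\xi'\in\operatorname{Lie}\mathbb T$ close to $\xi$, the form $\eta'=\eta/\eta(\xi')$ is a contact form with kernel $\D$ and Reeb field $\xi'$ (cf. \cite{BG08}). We keep $J$ and replace $h$ by $h/\eta(\xi')$. This preserves both the K-contact condition and \eqref{eq: Lambda}, and the strict curvature inequalities persist when $\xi'$ is close enough to $\xi$. We choose $\xi'$ rational and rename $\eta'$ as $\eta$.

From now on, then, the Reeb flow is a locally free action of a circle $S^1\subset\mathbb T$, and $M=S/S^1$ is a compact orbifold. We retain the torus $\mathbb T$, whose Lie algebra contains the original Reeb field.

\subsection{Holomorphic curves in the leaf space}
Let $\Sigma$ be an open subset of $\C$ or the cylinder $\C/2\pi i\Z$, with coordinate $x+iy$. A map $u:\Sigma\to M$ is represented by a smooth map $v:\Sigma\to S$, up to multiplication by a function $\Sigma\to S^1$. We have $u^*TM=v^*\D$, and $u_x,u_y$ are the $\D$-components of $v_x,v_y$. We call $u$ \emph{holomorphic} if $u_y=Ju_x$. Its \emph{area} is $\int u^*\omega$, which is uniformly comparable to $\int|u_x|^2\,dx\,dy$.

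Locally $u$ is a $J$-holomorphic map into a slice of the action, and the slices have uniformly bounded geometry. A \emph{plane} is a nonconstant holomorphic map $\C\to M$ of finite area. We write $\Delta_r=\{|z|<r\}$. We use the following standard facts; see \cite{MS12}, \cite{CR02} for orbifolds, and \cite{Bro78} for the rescaling argument in (F1).
\begin{itemize}
\item[(F1)] A local bound on $|u_x|$ gives local bounds on all derivatives, and hence convergent subsequences. Either there is a nonconstant holomorphic map $\C\to M$ with bounded derivative, or $|u_x(0)|$ is bounded over all holomorphic maps $\Delta_1\to M$.
\item[(F2)] A plane $u$ extends over $\infty$ as an orbifold sphere. That is, there are a point $p\in S$, an element $\gamma\in S^1$ of order $m\ge1$ fixing $p$, and a holomorphic germ $\tilde u$ into the slice at $p$, such that
\[
\tilde u(0)=p,\qquad \tilde u(e^{2\pi i/m}s)=\gamma\,\tilde u(s),\qquad u(s^{-m})=\tilde u(s)\ \text{ in }M.
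\]
We call $p$ an \emph{end point} and $\gamma$ the \emph{holonomy} of $u$. A \emph{framing at $p$} is a choice of $\tilde u$ together with this last identification. Smooth sections of $u^*TM$ at $\infty$ are equivariant sections along $\tilde u$.
\item[(F3)] If planes converge on compact sets to a plane and their areas converge to its area, then they converge smoothly as orbifold spheres.
\item[(F4)] The linearized operator on an orbifold sphere is Fredholm. If it is surjective on the sections that satisfy given point constraints, the constrained moduli space is smooth there, and its tangent space is the kernel.
\end{itemize}
By Stokes' theorem, the area of a plane is determined by $\gamma$ modulo the period of the circle action. The stabilizers have bounded order, so the areas of planes form a discrete set of positive numbers.

Differentiating $u_x+Ju_y=0$ along a variation field $V$ gives
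\[
\nabla_xV+J\nabla_yV+T(V,u_x)+JT(V,Ju_x)=0.
\]
The complex bilinear part of the torsion cancels. So the linearized operator is
\begin{equation}\label{eq: L}
L=L_0+A,\qquad L_0V=\nabla_xV+J\nabla_yV,\qquad AV=2N(V,u_x).
\end{equation}
Here $L_0$ is complex linear and $A$ is antilinear. The equation $LV=0$ does not depend on the conformal coordinate.

\section{An $L^2$ estimate}\label{sec: estimate}

Let $u:\Sigma\to M$ be holomorphic and let $\varphi$ be a smooth function on $\Sigma$. In the next lemma, norms and adjoints refer to the real inner product $\int h(V,W)e^{-\varphi}\,dx\,dy$.

\begin{lemma}\label{lem: L2}
Suppose that $\varphi_{xx}+\varphi_{yy}+c|u_x|^2\ge\mu$ for a continuous function $\mu\ge0$. Then every compactly supported smooth section $W$ satisfies
\begin{equation}\label{eq: apriori}
\|A^*W\|\le\theta\|L_0^*W\|,\qquad
\|L^*W\|\ge(1-\theta)\|L_0^*W\|\ge(1-\theta)\|\mu^{1/2}W\|.
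\end{equation}
If $\mu>0$ and $\|\mu^{-1/2}f\|<\infty$, the equation $LV=f$ has a solution, depending linearly on $f$, with $\|V\|\le(1-\theta)^{-1}\|\mu^{-1/2}f\|$.
\end{lemma}

\begin{proof}
We have $L_0^*=-\nabla_x+J\nabla_y+\varphi_x-J\varphi_y$. Hence
\[
[L_0,L_0^*]=2JR(u_x,u_y)+\varphi_{xx}+\varphi_{yy},
\]
and therefore $\|L_0^*W\|^2\ge\int q(W)e^{-\varphi}$, where
\[
q(W)=2B(u_x,W)+(\varphi_{xx}+\varphi_{yy})|W|^2.
\]
Since $|A^*W|=2|N_{u_x}^*W|$, the inequality \eqref{eq: theta} gives $q(W)\ge\theta^{-2}|A^*W|^2+\mu|W|^2$. This proves \eqref{eq: apriori}. Thus $L^*W\mapsto\langle f,W\rangle$ is a bounded functional on the image of $L^*$. Its Riesz representative in the closure of that image is the required $V$.
\end{proof}

\begin{remark}\label{rem: poles}
To impose vanishing at the origin, we add $2k\log|z|$ to $\varphi$ and work on the punctured domain. An $L^2$ solution of $LV=f$ with $f$ smooth extends smoothly across a puncture, because no nonzero distribution in $H^{-1}$ is supported at a point. Finiteness of $\int|V|^2|z|^{-2k}$ then forces $V=O(|z|^k)$. The same applies at the point $\infty$ of a plane, in the coordinate $s$.
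\end{remark}

On the disc, a slightly superharmonic weight is also allowed. Put $\sigma=(1-|z|^2)^{-1}$ and $\kappa=(1-\theta)^2/2$.

\begin{lemma}\label{lem: hardy}
Let $u:\Delta_1\to M$ be holomorphic and let $k\in\{0,2\}$. Whenever the right side below is finite, $LV=f$ has a solution on $\Delta_1\setminus\{0\}$, depending linearly on $f$, with
\[
\int|V|^2\sigma^{\kappa}|z|^{-2k}\le\kappa^{-2}\int|f|^2\sigma^{\kappa-2}|z|^{-2k}.
\]
\end{lemma}

\begin{proof}
Let $\psi=\log\sigma$. Its Laplacian is $4\sigma^2$, and $|\nabla\psi|\le2\sigma$. Consider the weights $\varphi=\lambda\psi+2k\log|z|$. Under the isometry $W=e^{\varphi/2}Y$ with the unweighted $L^2$ space, the weighted adjoint becomes
\[
E_\lambda Y=L^\dagger Y+\tfrac12(\varphi_x-J\varphi_y)Y,
\]
where $L^\dagger$ is the unweighted adjoint. For $\lambda=2\kappa=(1-\theta)^2$, Lemma \ref{lem: L2} gives $\|E_{2\kappa}Y\|\ge4\kappa\|\sigma Y\|$. Also $|E_{2\kappa}Y-E_{-\kappa}Y|\le3\kappa\sigma|Y|$. So $\|E_{-\kappa}Y\|\ge\kappa\|\sigma Y\|$, and we conclude by duality as before.
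\end{proof}

\section{Existence of a plane}\label{sec: existence}

The section $zu_x=xu_x+yu_y$ is the variation field of $u(e^tz)$, so it lies in $\ker L$. Fix a cutoff function $\chi_0$, equal to $1$ near $0$ and supported in $\Delta_{1/2}$. Then $f_0=L(\chi_0zu_x)$ is supported away from $0$. If $LV_1=f_0$ and $V_1=O(|z|^2)$, the section $V_0=\chi_0zu_x-V_1$ satisfies
\begin{equation}\label{eq: dilation}
LV_0=0,\qquad V_0(0)=0,\qquad\nabla_xV_0(0)=u_x(0).
\end{equation}
Both steps of the construction move $u$ along such a section.

\begin{lemma}\label{lem: brody}
There is a nonconstant holomorphic map $\C\to M$ with bounded derivative.
\end{lemma}

\begin{proof}
Suppose not. By (F1), the supremum $K$ of $|u_x(0)|$ over holomorphic maps $\Delta_1\to M$ is finite. It is positive because small nonconstant discs exist. Composing with automorphisms of the disc shows that all such maps satisfy $|u_x|\le K\sigma$. Hence the supremum is attained by some $u$.

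Lemma \ref{lem: hardy} with $k=2$ and Remark \ref{rem: poles} give $V_0$ satisfying \eqref{eq: dilation} and $\int|V_0|^2\sigma^\kappa<\infty$. Lemma \ref{lem: hardy} with $k=0$ gives the right inverse required in Lemma \ref{lem: perturb}, for the weights $w=w'=\sigma^{\kappa-2}$.

For small $\delta>0$, choose a cutoff $\chi$ equal to $1$ on $\Delta_{1-\delta}$ and supported in $\Delta_{1-\delta/2}$. In Lemma \ref{lem: perturb} we can then take $b=C\delta^{-1+\kappa/2}$. Put $t=\delta^{1-\kappa/4}$. As $\delta\to0$ we have $bt\to0$ and $\delta=o(t)$.

Applying the lemma to $tV_0$ gives a holomorphic map $u'=\exp_uV$ on $\Delta_{1-\delta}$, where $V=tV_0+o(t)$ in $C^1$ near the origin. By \eqref{eq: dilation}, the disc $z\mapsto u'((1-\delta)z)$ has derivative of length
\[
(1-\delta)(1+t+o(t))K>K
\]
at $0$. This contradicts the definition of $K$.
\end{proof}

\begin{proposition}\label{prop: plane}
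There is a plane in $M$.
\end{proposition}

\begin{proof}
Suppose not. Let $\mathcal B$ be the set of holomorphic maps $u:\C\to M$ with $\sup|u_x|\le1$ and $|u_x(0)|\ge\frac12$. This set is compact by (F1), and all its members have infinite area. Consequently:
\begin{equation}\label{eq: area}
\text{for every $a$ there is $r(a)$ such that }\int_{\Delta_{r(a)}}|u_x|^2\ge a\ \text{ for all }u\in\mathcal B.
\end{equation}

\emph{Step 1.} We claim that there are constants $\delta\in(0,1)$ and $C$ such that every $u\in\mathcal B$ has a holomorphic perturbation $u'=\exp_uV$, defined on all of $\C$, with
\begin{equation}\label{eq: step}
|u'_x(0)|\ge(1+\delta)|u_x(0)|,\qquad|V|+|\nabla V|\le C(1+|z|^2)^{-1}.
\end{equation}

By \eqref{eq: area}, there is a smooth function $0\le\vartheta\le1$, supported in a disc independent of $u$, with $c\int\vartheta|u_x|^2=20\pi$. Let $U$ be the logarithmic potential whose Laplacian is $c\vartheta|u_x|^2$. Then $U-5\log(1+|z|^2)$ is bounded, uniformly in $u$. Put $w=(1+|z|^2)^2$.

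The weight $\varphi=-U+3\log(1+|z|^2)$ satisfies the hypothesis of Lemma \ref{lem: L2} with $\mu=12/w$, and $e^{-\varphi}$ is comparable to $w$. We get a right inverse $G$ of $L$ with
\[
\int|Gf|^2w\le C\int|f|^2w^2.
\]
The weight $-U+\log(1+|z|^2)+4\log|z|$ similarly gives a solution of $LV_1=f_0$ with $V_1=O(|z|^2)$ and $\int|V_1|^2w\le C$. So we have $V_0$ as in \eqref{eq: dilation} with $\int|V_0|^2w\le C$.

Apply Lemma \ref{lem: perturb} to $tV_0$, with $w'=w^2$, $\chi=1$ and $b=1$. The resulting map satisfies $|u'_x(0)|\ge(1+t)|u_x(0)|-Ct^2$. Fixing a small $t$ and using \eqref{eq: sobolev} proves the claim.

\emph{Step 2.} Start with the curve $u_0$ of Lemma \ref{lem: brody}. Given $u_j$, put $P_j=\sup|\partial_xu_j|$ and choose $z_j$ with $|\partial_xu_j(z_j)|\ge P_j/(1+\delta/4)$. The map $z\mapsto u_j(z_j+z/P_j)$ lies in $\mathcal B$. Apply Step 1 to it and undo the change of variable. This gives $u_{j+1}=\exp_{u_j}V_j$ with $(1+\delta/2)P_j\le P_{j+1}<\infty$ and
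\begin{equation}\label{eq: iteration}
|V_j|+P_j^{-1}\big||\partial_xu_{j+1}|-|\partial_xu_j|\big|\le\frac{C}{1+P_j^2|z-z_j|^2}.
\end{equation}

We have $|\partial_xu_{j+1}(z_{j+1})|\ge(1+\delta/8)P_j$. So \eqref{eq: iteration} forces $|z_{j+1}-z_j|\le C'/P_j$. The $P_j$ grow geometrically, and hence all $z_j$ lie in some disc $\Delta_{R-1}$.

On the circle $|z|=R$, the estimate \eqref{eq: iteration} shows that $\sum_j(|V_j|+|\nabla V_j|)$ and $\sup_j|\partial_xu_j|$ are bounded; for $\nabla V_j$ we use \eqref{eq: step}, which gives $|\nabla V_j|\le CP_j^{-1}$ there. Since $\omega$ is closed, Stokes' theorem on the homotopies $\exp_{u_j}(\tau V_j)$, $0\le\tau\le1$, bounds the areas of $u_j|_{\Delta_R}$ independently of $j$.

On the other hand, \eqref{eq: area} gives $\int|\partial_xu_j|^2\ge a$ on the disc of radius $r(a)/P_j$ about $z_j$. This disc lies in $\Delta_R$ for large $j$. As $a$ is arbitrary, we have a contradiction.
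\end{proof}

\section{Planes of least area}\label{sec: least area}

\subsection{The moduli space}
Let $a_0$ be the least area of a plane. We call planes of area $a_0$ \emph{minimal}.

For any plane $u$, there are a \emph{bounded} smooth function $\varphi_0$ on $\C$ and $\varepsilon>0$ such that
\begin{equation}\label{eq: phi0}
(\varphi_0)_{xx}+(\varphi_0)_{yy}+c|u_x|^2\ge4\varepsilon(1+|z|^2)^{-2}.
\end{equation}
Indeed, take $\varphi_0=-U+\varepsilon\log(1+|z|^2)$, where $U$ is the potential of a nonzero compactly supported density $c\vartheta|u_x|^2$ with $0\le\vartheta\le1$, and $4\pi\varepsilon$ is its mass.

\begin{lemma}\label{lem: regular}
\begin{enumerate}
\item On any plane, $L$ is surjective on the sections that vanish at both $0$ and $\infty$.
\item Every sequence of minimal planes has a subsequence that converges, after affine reparametrization, to a minimal plane as orbifold spheres.
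\end{enumerate}
\end{lemma}

\begin{proof}
(1) The operator has closed range, so it suffices to solve $LV=f$ for $f$ smooth and compactly supported in $\C^*$. Use Lemma \ref{lem: L2} with the weight $\varphi_0+2\log|z|$. The solution is square integrable for the measure $|z|^{-2}dx\,dy$. Near $\infty$ this measure is $m^2|s|^{-2}$ times Lebesgue measure in $s$. By Remark \ref{rem: poles}, $V$ is smooth and vanishes at both points.

(2) The derivative of a plane tends to zero at $\infty$. Reparametrize so that $\max|u_x|=|u_x(0)|=1$. A subsequence converges on compact sets to a plane of area at most $a_0$, hence of area exactly $a_0$. Now apply (F3).
\end{proof}

Take a minimal plane, with holonomy $\gamma$ of order $m$. Let $Z$ be the component of the fixed set of $\gamma$ in $S$ that contains its end point. The end points of minimal planes with holonomy $\gamma$ form a subset of $Z$ which is open by Lemma \ref{lem: regular}(1) and closed by Lemma \ref{lem: regular}(2). So every point of $Z$ occurs.

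The submanifold $Z$ is $\mathbb T$-invariant, and $\omega$ is nondegenerate on the $J$-invariant bundle $TZ\cap\D$. Let $Y$ generate a dense subgroup of $\mathbb T$, and let $p$ be a critical point of $\eta(Y)$ on $Z$. Since $d(\eta(Y))=-\iota_Y\omega$, the vector $Y_p$ is tangent to the circle orbit $O$ of $p$. Thus $O$ is $\mathbb T$-invariant. If $\mathbb T_p$ is the identity component of the stabilizer of $p$, then
\begin{equation}\label{eq: torus}
\mathbb T=S^1\cdot\mathbb T_p.
\end{equation}

Let $\PP$ be a connected component of the space of minimal planes with holonomy $\gamma$, framed at $p$. A framed plane has no automorphisms, so $\PP$ is a manifold by (F4). Its tangent space at $u$ consists of the $V\in\ker L$ with $V(\infty)=0$.

The group $\C^*\ltimes\C$ acts on $\PP$. An element $\lambda\in\C^*$ replaces $\tilde u(s)$ by $\tilde u(\lambda s)$ and $u(z)$ by $u(\lambda^{-m}z)$. An element $t\in\C$ replaces $u(z)$ by $u(z+t)$. The action is proper because the maps are nonconstant, and the quotient is compact by Lemma \ref{lem: regular}(2). The torus $\mathbb T_p$ also acts on $\PP$, and the two actions commute.

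Let $\widehat\PP\to\PP$ be the circle bundle whose points are planes in $\PP$ together with a lift of $u(0)$ to $S$. By Lemma \ref{lem: regular}(1), the evaluation map $\ev:\widehat\PP\to S$ is a submersion. It is invariant under $\C^*$.

\subsection{A substitute for bend-and-break}
In the integrable case, Mori's argument bounds $\dim\PP$ by using the complex structure of the moduli space. Here we use a symplectic structure instead.

\begin{proposition}\label{prop: dimension}
The fibers of $\ev$ have dimension two. Hence $\dim\PP=2n+2$, and evaluation at $0$ is a local diffeomorphism of orbifolds $\PP/\C^*\to M$.
\end{proposition}

\begin{proof}
The image of $\ev$ is open, so it contains a point $q\notin O$. Let $F=\ev^{-1}(q)$. Then $F/\C^*$ is compact. Indeed, after the reparametrization in Lemma \ref{lem: regular}(2), the marked points cannot tend to $\infty$, because $q\notin O$.

We now write $z=e^{x+iy}$ and regard each $u\in F$ as a map on the cylinder. By Remark \ref{rem: poles},
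\[
T_uF=\mathcal K:=\{V\in L^2(dx\,dy):LV=0\}.
\]
These sections and $u_x$ decay exponentially as $|x|\to\infty$. So do their derivatives, locally uniformly on $F$. Define a two-form on $F$ by
\[
\Omega(V,W)=\int\omega(V,W)\,dx\,dy .
\]

\emph{Step 1: $\Omega$ is nondegenerate.} We use \eqref{eq: apriori} on the cylinder with $\varphi=0$. Note that $\mathcal K$ is the orthogonal complement of $L^*C_c^\infty$. Let $V\in\mathcal K$ satisfy $\Omega(V,\cdot)=0$.

In Theorem \ref{thm: main} we have $\omega=h(J\cdot,\cdot)$, so $JV\perp\mathcal K$. Hence $JV=\lim L^*W_j$ for compactly supported sections $W_j$. By \eqref{eq: apriori}, the sequences $L_0^*W_j$ and $A^*W_j$ have limits $\alpha$ and $\beta$, with
\[
JV=\alpha+\beta,\qquad\|\beta\|\le\theta\|\alpha\|.
\]
Since $A^*$ is antilinear, $L^*(JW_j)\to J(\alpha-\beta)$. This limit is orthogonal to $V\in\mathcal K$. Therefore
\[
0=\langle JV,\alpha-\beta\rangle=\|\alpha\|^2-\|\beta\|^2\ge(1-\theta^2)\|\alpha\|^2,
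\]
and $V=0$.

In Theorem \ref{thm: hermitian}, we use the identity $L(JV)=-2JAV$. For compactly supported $W$ it gives
\[
|\langle L(JV),W\rangle|\le2\|V\|\,\|A^*W\|\le\frac{2\theta}{1-\theta}\|V\|\,\|L^*W\|.
\]
So there is $E$ with $LE=L(JV)$ and $\|E\|\le\frac{2\theta}{1-\theta}\|V\|$. Then $JV-E\in\mathcal K$, and \eqref{eq: Lambda} yields
\[
0=\Omega(V,JV-E)\ge\Big(1-\frac{2\theta\Lambda}{1-\theta}\Big)\|V\|^2.
\]
The coefficient is positive because $\theta<1/(1+2\Lambda)$. Again $V=0$.

\emph{Step 2: the reduced form is exact.} Let $\omega_{x,y}$ be the pullback of $\omega$ to $F$ by evaluation at $(x,y)$. Since $\omega$ is closed, $\partial_x\omega_{x,y}=d\beta_{x,y}$, where $\beta_{x,y}(V)=\omega(u_x,V)$ at that point. Integrating by parts in $x$, we obtain
\[
\Omega=d\Theta,\qquad\Theta=-\int x\,\beta_{x,y}\,dx\,dy.
\]
The one-form $\Theta$ is invariant under rotations of the cylinder. On their generator $u_y$ it takes the value $-I(u)$, where
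\[
I(u)=\int x\,u^*\omega.
\]
By Cartan's formula, $I$ is a moment map for the rotations.

Translating $x$ by $\tau$ changes $I$ by $-a_0\tau$. So $0$ is a regular value of $I$, and the symplectic quotient at level $0$ is the compact orbifold $F/\C^*$. On $I^{-1}(0)$ the form $\Theta$ is invariant and vanishes on $u_y$. It therefore descends to a primitive of the reduced symplectic form. By Stokes' theorem, a compact exact symplectic orbifold has dimension zero. Hence $\dim F=2$.
\end{proof}

\section{The covering map}\label{sec: covering}

\subsection{Proof of Theorems \ref{thm: main} and \ref{thm: hermitian}}
Choose complex valued coordinates $\zeta_1,\dots,\zeta_n$ on the slice at $p$, centered at $p$, in which the stabilizer of $p$ in $\mathbb T$ acts diagonally and $J=i$ at the origin. Then $\gamma$ multiplies $\zeta_l$ by $e^{2\pi ia_l/m}$ for a unique integer $1\le a_l\le m$. In these coordinates the Cauchy--Riemann equation has the form
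\begin{equation}\label{eq: CR}
\partial_{\bar s}\tilde u=Q(\tilde u)\,\overline{\partial_s\tilde u},\qquad Q(0)=0,
\end{equation}
for a smooth matrix function $Q$.

Write $\sum c_{jk}s^j\bar s^k$ for the Taylor series of $\tilde u$. We call the coefficients $c_{j0}$ \emph{pure}. By \eqref{eq: CR}, each $c_{jk}$ with $k\ge1$ is a polynomial, without constant or linear terms, in the coefficients of lower total degree and their conjugates. By equivariance, the only pure coefficient of degree at most $m$ that can occur in the $l$-th component is that of $s^{a_l}$. Call it $\nu_l(u)$.

This defines a map $\nu:\PP\to\C^n$. It is equivariant for $\mathbb T_p$, and for $\C^*$ acting with weights $a_1,\dots,a_n$. It is invariant under translations, since these change $s$ by $O(s^{m+1})$.

\begin{lemma}\label{lem: nu}
The map $\nu$ induces a diffeomorphism $\PP/\C\to\C^n\setminus\{0\}$.
\end{lemma}

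\begin{proof}
We first show that $\nu$ is a submersion. The linearization of \eqref{eq: CR} determines the non-pure coefficients of a solution recursively, and leaves the pure ones free. So there is an equivariant polynomial section $\tilde V$ along $\tilde u$, with $\tilde V(0)=0$ and arbitrarily prescribed coefficients of $s^{a_l}$, that solves the linearized equation up to $O(|s|^{4m})$.

Cut $\tilde V$ off to obtain a section $V'$ along $u$. In the coordinate $z$ we have $LV'=O(|z|^{-4})$. By Lemma \ref{lem: L2} and \eqref{eq: phi0}, we can solve $LV''=LV'$ with $\int_\C|V''|^2dx\,dy<\infty$. Near $\infty$ this measure is $m^2|s|^{-2m-2}$ times Lebesgue measure in $s$, so $V''=O(|s|^{m+1})$. Thus $V'-V''$ is tangent to $\PP$ and has the prescribed image under $d\nu$.

By Proposition \ref{prop: dimension}, $\nu$ is now a local diffeomorphism on $\PP/\C$. It omits $0$, since otherwise it would be constant on an orbit of $\C^*$, and these orbits have positive dimension. The quotients of $\PP/\C$ and of $\C^n\setminus\{0\}$ by $\R_+\subset\C^*$ are compact manifolds, so $\nu$ is a covering. Its target is simply connected because $n\ge2$.
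\end{proof}

The principal $\C$-bundle $\PP\to\C^n\setminus\{0\}$ has affine fibers, and $\C^*\times\mathbb T_p$ acts properly on its base. It therefore has a smooth equivariant section $\nu\mapsto u_\nu$. The map $(\nu,t)\mapsto u_\nu(\cdot+t)$ identifies $\PP$ with $(\C^n\setminus\{0\})\times\C$, on which $\C^*$ acts with weights $(a_1,\dots,a_n,m)$.

Let $\mathbb P=\CP(a_1,\dots,a_n,m)$ be the weighted projective orbifold. Proposition \ref{prop: dimension} says that
\[
e:\mathbb P\setminus\{[0:1]\}\longrightarrow M,\qquad e[\nu:t]=u_\nu(t),
\]
is a local diffeomorphism of orbifolds. It is $\mathbb T_p$-equivariant.

\begin{lemma}\label{lem: extend}
The map $e$ extends to a $C^1$ local diffeomorphism of orbifolds $\mathbb P\to M$.
\end{lemma}

\begin{proof}
In the chart $t=1$ of $\mathbb P$ and the slice at $p$, the framing represents $e$ by $\nu\mapsto\tilde u_\nu(1)$. This map is equivariant for the cyclic groups of order $m$.

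Write $\nu=\rho\cdot\nu^0$, using the weighted action, with $\rho>0$ and $|\nu^0|=1$. Then $\tilde u_\nu(1)=\tilde u_{\nu^0}(\rho)$, and Taylor's formula gives
\[
\tilde u_\nu(1)=\sum_{j+k\le m}c_{jk}(u_\nu)+\mathcal R(\nu).
\]
By the recursion following \eqref{eq: CR}, the sum is a polynomial in $\nu$ and $\bar\nu$ with linear part $\nu$ and no constant term.

The remainder $\mathcal R$ is $O(\rho^{m+1})$, and so are $\rho\,\partial_\rho\mathcal R$ and the first derivatives of $\mathcal R$ in $\nu^0$. Hence its derivatives in $\nu_l$ and $\bar\nu_l$ are $O(\rho^{m+1-a_l})$, which is $O(\rho)$. So $e$ extends to a $C^1$ map whose derivative at $\nu=0$ is the identity.
\end{proof}

It remains to lift $e$ to the circle bundles. The torus $G=U(1)\times\mathbb T_p$ acts linearly on $S^{2n+1}$, with $S^{2n+1}/U(1)=\mathbb P$. Pulling back $S\to M$ gives a $G$-equivariant principal circle bundle over $S^{2n+1}$.

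Such bundles are classified by $H^2_G(S^{2n+1};\Z)$ \cite{HY76}. This group equals $H^2(BG;\Z)$, the character group of $G$. So the bundle is a product twisted by a character $\chi:G\to S^1$. Equivalently, $e$ lifts to a $C^1$ map $\Phi:S^{2n+1}\to S$ satisfying
\[
\Phi(g\cdot v)=\varrho(g)\cdot\Phi(v),\qquad\varrho(\lambda,\tau)=\chi(\lambda,\tau)\,\tau\in\mathbb T.
\]

The character $\chi$ is nontrivial on $U(1)$. Otherwise $\Phi$ would descend to a lift $\mathbb P\to S$ of $e$. The pullback of $\omega=d\eta$ would then have integral zero on every closed surface in $\mathbb P$. But the closure of the curve $t\mapsto[\nu:t]$ is mapped onto a plane of area $a_0>0$.

Thus $\Phi$ is a local diffeomorphism both along the circle orbits and transversally to them. Approximate it in $C^1$ by a smooth equivariant map. We obtain a smooth equivariant local diffeomorphism of closed manifolds, which is a covering.

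By \eqref{eq: torus}, the homomorphism $\varrho:G\to\mathbb T$ is surjective. So the original Reeb field lifts to a diagonal linear vector field on $S^{2n+1}$. This field has no zeros, so its weights are nonzero. Conjugating some of the coordinates makes them all positive. This proves both theorems. \qed

\subsection{Applications}
Theorem \ref{thm: main} obstructs all invariant almost complex structures at once, whereas Theorem \ref{thm: HS} obstructs only the integrable ones.

\begin{corollary}
Let $\eta$ be a contact form on an exotic sphere of dimension at least five, or on a standard sphere of such dimension where the Reeb flow is not smoothly conjugate to a linear flow. Then no K-contact structure with contact form $\eta$ satisfies \eqref{eq: main}.
\end{corollary}

This applies, for example, to the weighted contact forms on exotic Brieskorn spheres (cf. \cite{BG08}).

Next, let $(M,J,h)$ be a compact connected almost Hermitian manifold with $B>0$. Its Chern--Ricci form $\operatorname{Ric}$ is closed and represents $2\pi c_1(M)$. It satisfies $\operatorname{Ric}(X,JX)=\sum_jB(X,e_j)>0$ for $X\neq0$ and a unitary frame $e_j$. Put
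\[
\Lambda=\frac{\max_{|X|=|Y|=1}|\operatorname{Ric}(X,Y)|}{\min_{|X|=1}\operatorname{Ric}(X,JX)} .
\]

\begin{corollary}
If $\dim M=2n\ge4$ and $B(X,Y)>2(1+2\Lambda)^2|N_X^*Y|^2$ for all nonzero $X,Y$, then $M$ is diffeomorphic to $\CP^n$.
\end{corollary}

\begin{proof}
Let $S$ be the unit circle bundle of the anticanonical bundle. A constant multiple of its connection form is a contact form satisfying \eqref{eq: Lambda}. In the proof above the circle action is free, so $m=1$ and $e$ is a covering $\CP^n\to M$. A deck transformation fixes $e^*[\operatorname{Ric}]\ne0$, so it acts trivially on rational cohomology. Its Lefschetz number is then $n+1$. Hence it has a fixed point and is the identity.
\end{proof}

\subsection{Questions}\label{subsec: questions}
Our argument leaves three problems open.

Under the hypothesis of Theorem \ref{thm: main}, is the pullback of $\D$ to $S^{2n+1}$ the standard contact structure?

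Can the term $2|N_X^*Y|^2$ be omitted? It is used to control the antilinear part of $L$ in Lemma \ref{lem: L2}, but we know of no counterexample without it.

Is there a version for nonnegative curvature, extending the theorems of \cite{Mok88,HS15,Li26} to non-integrable structures? The construction of Proposition \ref{prop: plane} needs the constant $c$ in \eqref{eq: theta} to be positive.

\appendix
\section{Perturbation of holomorphic curves}\label{app}

Let $(\Sigma,\sigma)$ be either $(\C,1)$ or $(\Delta_1,(1-|z|^2)^{-1})$, and fix a constant $K$. Let $u:\Sigma\to M$ be holomorphic with $|u_x|\le K\sigma$. Let $0<w\le w'$ be smooth functions with $|\nabla\log w|+|\nabla\log w'|\le K\sigma$. Put
\[
\|V\|_{k,w}^2=\sum_{j\le k}\int_\Sigma|\nabla^jV|^2\sigma^{2-2j}w\,dx\,dy.
\]
The constants below depend only on $K$ and the geometry of $S$.

Cover $\Sigma$, with bounded overlap, by discs with centers $z$ and radii $1/(8\sigma(z))$, and rescale each to unit size. On these discs $u$ has bounded derivatives of all orders by (F1), and $\sigma$, $w$, $w'$ vary by bounded factors. The local Sobolev and elliptic inequalities therefore give
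\begin{align}
|V|+\sigma^{-1}|\nabla V|&\le Cw^{-1/2}\|V\|_{3,w},\label{eq: sobolev}\\
\|V\|_{3,w}&\le C\big(\|\sigma^{-1}LV\|_{2,w}+\|V\|_{0,w}\big).\label{eq: elliptic}
\end{align}

\begin{lemma}\label{lem: perturb}
Suppose that $L$ has a linear right inverse $G$ with $\|Gf\|_{0,w}\le K\|\sigma^{-1}f\|_{0,w'}$. Let $\chi$ be a smooth function with $|\nabla^j\chi|\le K\sigma^j$ for $j\le2$, and assume that $w'\le b^2w^2$ on its support.

There are constants $\varepsilon,C>0$ with the following property. If $LV_0=0$ and $b\|V_0\|_{0,w}\le\varepsilon$, then there is a section $V$ with
\[
\|V\|_{3,w}\le C\|V_0\|_{0,w},\qquad\|V-V_0\|_{3,w}\le Cb\|V_0\|_{0,w}^2,
\]
such that $\exp_uV$ is holomorphic on the interior of $\{\chi=1\}$.
\end{lemma}

\begin{proof}
The exponential map is that of the transverse connection, taken in slices. After parallel transport, the Cauchy--Riemann equation for $\exp_uV$ reads $LV+\mathcal Q(V)=0$. Here
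\[
\mathcal Q(V)=\mathcal Q_0(V)u_x+\mathcal Q_1(V)\nabla V,
\]
with smooth coefficients $\mathcal Q_0(V)=O(|V|^2)$ and $\mathcal Q_1(V)=O(|V|)$.

On the support of $\chi$ we have $w^{-1}\le w'w^{-2}\le b^2$. So if $b\|V\|_{3,w}$ is small, then $V$ is small in $H^3$ on each rescaled disc that meets this support. In particular $\chi\mathcal Q(V)$ is defined.

In dimension two $H^2$ is an algebra. On each such disc, for two small sections,
\[
\|\sigma^{-1}\chi(\mathcal Q(V)-\mathcal Q(V'))\|_{H^2}\le C\big(\|V\|_{H^3}+\|V'\|_{H^3}\big)\|V-V'\|_{H^3}.
\]
Square this, multiply by $w'\le Cb^2w^2$, and sum over the discs. We get
\[
\|\sigma^{-1}\chi(\mathcal Q(V)-\mathcal Q(V'))\|_{2,w'}\le Cb\big(\|V\|_{3,w}+\|V'\|_{3,w}\big)\|V-V'\|_{3,w}.
\]
By \eqref{eq: elliptic}, we also have $\|Gf\|_{3,w}\le C\|\sigma^{-1}f\|_{2,w'}$ and $\|V_0\|_{3,w}\le C\|V_0\|_{0,w}$.

For small $\varepsilon$, the map $V\mapsto V_0-G(\chi\mathcal Q(V))$ is therefore a contraction of the ball $\|V\|_{3,w}\le2\|V_0\|_{3,w}$. Its fixed point satisfies $LV+\chi\mathcal Q(V)=0$ and the stated bounds.
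\end{proof}

\end{document}
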